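# Integral curves of every genus in large ample classes on K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be an ample class on any projective K3 surface over an algebraically closed field of characteristic zero. We prove that for all large $m$ the linear system $|mH|$ contains exponentially many integral rational curves, and integral curves of every geometric genus up to the arithmetic genus. This proves, in characteristic zero, the conjecture that every polarised K3 surface has infinitely many rational curves in multiples of the polarisation.

## 1. Introduction

Throughout, a *rational curve* is an integral curve of geometric genus $0$. For a curve or class $\Gamma$ on a K3 surface we write $p_a(\Gamma)=\Gamma^2/2+1$.

### Previous results

Chen, Gounelas and Liedtke [CGL, Theorem A] showed that a projective K3 surface in characteristic zero contains integral curves of any given geometric genus $g$ and unbounded degree. They also treated $g\le1$ in characteristic $p\ge5$. Their theorem does not specify the classes of these curves. The standard stronger conjecture is the following [Hu, Conjecture 13.0.2].

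> For every ample class $H$, there are infinitely many rational curves in $\bigcup_m|mH|$.

To our knowledge, the best results in characteristic zero were these.

* In Picard rank one the conjecture follows from Li–Liedtke [LL], with no control on which $m$ occur. On a very general polarised K3 surface every $m$ occurs, by Chen [Che].
* In Picard rank two, [CGL] gives rational curves in *primitive* ample classes satisfying numerical conditions. Non-primitive classes are treated in [CGL2] for *generic* lattice-polarised surfaces. Baltes [Ba] records the conjecture as open in ranks $\ge2$.
* For $g\ge1$, Chen–Gounelas [CG] found genus $g$ curves $C_n$ with $C_n^2\to\infty$, varying maximally in moduli. Whether $C_n^2\to\infty$ is possible for $g=0$ was asked in [CGL]. After Baltes's solution for elliptic surfaces [Ba], this remained open for non-elliptic surfaces of rank 3 or 4 with infinite automorphism group.

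### New results

**Theorem A.** *Let $X$ be a projective K3 surface over an algebraically closed field of characteristic zero. Fix a norm on $\operatorname{Pic}(X)_{\mathbb R}$ and a closed cone $\Sigma$ whose nonzero elements are ample. There is $c>0$ such that, for all but finitely many $L\in\Sigma\cap\operatorname{Pic}(X)$:*

1. *$|L|$ contains at least $2^{c\|L\|}$ rational curves;*
2. *$|L|$ contains an integral curve of geometric genus $g$ for every $0\le g\le p_a(L)$.*

**Corollary B.** *For every ample $H$ on $X$ there is $m_0$ such that, for all $m\ge m_0$ and $0\le g\le m^2H^2/2+1$, the system $|mH|$ contains an integral curve of geometric genus $g$.*

This proves the conjecture in characteristic zero and answers the question on self-intersections. It contains the characteristic zero case of [CGL, Theorem A], which we do not use.

One cannot replace $\Sigma$ by the whole ample cone. If $\operatorname{Pic}(X)$ is spanned by an elliptic fibre $F$ and a section $C$, then $C+nF$ is ample for $n\ge3$ and has no integral member.

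In positive characteristic we obtain only the following. The method does not apply to surfaces over $\overline{\mathbb F}_p$.

**Theorem C.** *Theorem A(1) also holds for K3 surfaces of odd Picard rank $\ge3$ over algebraically closed fields of odd characteristic.*

### Method

Following Bogomolov–Hassett–Tschinkel [BHT] and [LL], we lift rigid stable maps from a reduction of larger Picard rank. As in the appendix of [CGL], we order the components of a chain so that every node must be smoothed.

The main new point is that a single reduction supplies chains in all large classes near a given ray. We find rational curves on the reduction that meet each other far less than they meet a fixed curve. This forces enough distinct intersection points to build the chains. On uniruled reductions these curves have degree $O(\sqrt p)$, which keeps the chains rigid.

We use the following published results. Further inputs are stated in Sections 5 and 6.

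* **(F1)** On a K3 surface over any algebraically closed field, every nonzero effective class contains a sum of rational curves (Bogomolov–Mumford; see [LL, Theorem 1.1]).
* **(F2)** A K3 surface over a number field has infinitely many primes of good reduction at which the geometric Picard rank increases (Tayou [Ta, Theorem 1.1], extending [SSTT]).
* **(F3)** The Picard lattice of a uniruled K3 surface in characteristic $p$ has rank 22 [Sh], and its discriminant group is killed by $p$ ([Ar]; see [Hu, Chapter 17]).

## 2. Rigidity and lifting of chains

Let $Y$ be a K3 surface over an algebraically closed field $k$. A *chain* consists of rational curves $\Gamma_1,\dots,\Gamma_n\subset Y$ and points $x_j\in\Gamma_j\cap\Gamma_{j+1}$ such that
$$\Gamma_j\ne\Gamma_{j+1},\qquad x_j\ne x_{j+1}.$$
Non-consecutive curves may coincide. Gluing the normalisations at chosen preimages of the $x_j$ gives a genus $0$ stable map $f:T\to Y$, which we also call a chain. Its *class* is $\sum\Gamma_j$. It is *isolated* if it is an isolated point of the moduli space of genus $0$ stable maps to $Y$.

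For any map $f:T\to Y$ from a nodal curve, put
$$\delta(f)=\sup_{t\in T(k),\ n\ge1}\ \dim_k\operatorname{coker}\big(\mathcal O_{Y,f(t)}\to\mathcal O_{T,t}/\mathfrak m_t^n\big).$$
Each cokernel involves only the one or two branches of $T$ through $t$. Hence a chain satisfies
$$\delta(f)\le\max_j\big(p_a(\Gamma_j)+p_a(\Gamma_{j+1})+\Gamma_j\cdot\Gamma_{j+1}\big),\tag{2.1}$$
or $\delta(f)\le p_a(\Gamma_1)$ if it has one component. We will use the following observation.

$(*)$ *If $T$ has genus $0$ and $\delta(f)<\infty$, then each component maps birationally onto its image, and each node maps to a singular point of the reduced image.*

Indeed, a contracted component gives $\delta=\infty$. A component of degree $\ge2$ over its image has a point of ramification index $e\ge2$ over the normalised image. There all functions from $Y$ have order divisible by $e$, so again $\delta=\infty$. The same conclusion holds if the two branches at a node map to the same branch of the image.

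**Lemma 1.** *Let $A$ be a discrete valuation ring (DVR) with residue field $k$. Let $\mathcal T\to\mathcal Y$ be a stable map to a family of K3 surfaces over $A$, with special fibre $f$ and geometric generic fibre $F$. Then $\delta(F)\le\delta(f)$.*

*Proof.* After extending $A$, a given point $y$ of the geometric generic curve extends to a section through some $t\in T$. Let $Z\subset\mathcal T$ be the closure of the subscheme defined by $\mathfrak m_y^n$. Then $\mathcal O(Z)$ is local, and finite flat over $A$. The finite $A$-module $Q=\operatorname{coker}(\mathcal O_{\mathcal Y,f(t)}\to\mathcal O(Z))$ satisfies $\dim_k Q\otimes k\le\delta(f)$. So its rank, which bounds the dimension of the cokernel for $(F,y,n)$, is at most $\delta(f)$. ∎

The next lemma adapts to stable maps an idea of Ito–Ito–Liedtke [IIL], which goes back to Tate's theorem on genus change.

**Lemma 2.** *A chain $f$ is isolated if $Y$ is not uniruled, or if $\operatorname{char}k=p>3\delta(f)$.*

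*Proof.* Suppose $f$ is not isolated. Then it lies in a family over a smooth curve whose geometric generic member $F$, over a field $\Omega$, is not defined over $k$. By Lemma 1, $(*)$ applies to $F$. If all components of its image were defined over $k$, then $F$ would be too. So some component $\Gamma\subset Y_\Omega$ is a rational curve not defined over $k$, and $Y$ is uniruled. We may therefore assume $p>3\delta(f)$.

Let $B$ be the curve traced out by $\Gamma$ in its linear system on $Y$, and put $K=k(B)$, so that $\Omega=\overline K$. Shrink $B$ so that it is smooth and the universal curve $Z\subset Y\times B$ has integral fibres. The map $Z\to Y$ is generically étale, because a nonzero tangent vector to $B$ at $b$ gives a section of the line bundle that does not vanish identically on $Z_b$.

Let $W$ be the normalisation of $Z_K$. If $W$ were smooth over $K$, then $Z$ would be birationally ruled. The 2-form of $Y$ would pull back to a nonzero regular 2-form on a ruled surface, which is impossible. So $W_\Omega$ has a singular point $w$.

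Since $W$ is normal, $w$ is unibranch. Since $W$ is regular and $k$ is perfect, $\Omega^1_{W/k}$ is locally free of rank two. Thus its quotient $\Omega^1_{W/K}$ is locally generated by two elements, and $w$ is a plane branch $G(u,v)=0$. The factorisation $\mathbb P^1\to W_\Omega\to Y_\Omega$ shows that its delta invariant satisfies
$$1\le\delta_w\le\delta(F)\le\delta(f).$$

Put $\tau=\dim\Omega[[u,v]]/(G,G_u,G_v)$. The non-smooth subscheme of $W$ is defined over $K$. Its residue fields are inseparable over $K$, because a regular point with separable residue field is smooth. Hence $\tau\ge p$.

On the other hand, the multiplicity $m$ of $w$ satisfies $m\le\delta_w+1<p$. Choose $u$ of order $m$ on the normalisation, so that $du$ has order $m-1$. The generator $du/G_v$ of the dualising module has a pole of order $2\delta_w$ there. Hence
$$\tau\le\operatorname{ord}G_v=2\delta_w+m-1\le3\delta_w<p,$$
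a contradiction. ∎

Now let $R$ be a complete DVR with residue field $k$. Let $\mathcal X/R$ be a smooth projective family of K3 surfaces with special fibre $Y$.

The next lemma is the semiregularity argument of Bloch, Ran and Voisin; compare [BHT] and [CGL, Theorem 2.11]. We include a proof because we need it also when $Y$ is supersingular or $p$ divides the class.

**Lemma 3.** *Let $\mathcal L$ be a line bundle on $\mathcal X$ whose restriction $L$ to $Y$ is ample. An isolated chain $f:T\to Y$ of class $L$ extends to a stable map to $\mathcal X$ after a finite extension of $R$.*

*Proof.* Let $\Theta$ be the tangent bundle of $Y$ and $\theta$ a nonzero 2-form. Contracting with $\theta$ and pulling back gives a generically surjective map $f^*\Theta\to\omega_T$. It induces a surjection
$$\sigma:H^1(T,f^*\Theta)\to H^1(T,\omega_T)=k.$$
We claim that $\sigma$ kills all obstructions to extending $f$ along deformations of $T$.

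Granting the claim, apply the usual dimension estimate [Ko, I.2] over the stack of nodal genus $0$ curves, which is smooth of relative dimension $-3$ over $R$. Since $\chi(f^*\Theta)=2$, the stack of stable maps to $\mathcal X/R$ has dimension at least
$$\dim R-3+h^0(f^*\Theta)-\big(h^1(f^*\Theta)-1\big)=1$$
at $f$. Its special fibre has dimension $0$ at $f$. So a component through $f$ dominates $\operatorname{Spec}R$, as required.

To prove the claim, let $A'\to A$ be a small extension of Artin local $R$-algebras, with kernel $k\epsilon$. Let $T'$ deform $T$ over $A'$, and let $f_A:T'_A\to\mathcal X_A$ deform $f$. Denote by $o\in H^1(T,f^*\Theta)$ the obstruction to extending $f_A$ to $T'$.

The map $f_A$ is finite, and $f_{A*}\mathcal O$ is locally the cokernel of a square matrix. The determinant defines a relative Cartier divisor $D_A$ deforming $D=f_*T$. Since $H^1(\mathcal O_Y)=0$, we have $\mathcal O(D_A)\cong\mathcal L_A$. Since $H^1(Y,L)=0$, the divisor $D_A$ extends to a divisor $D''$ over $A'$.

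Choose a finite set $P$ of smooth points of $D_{\rm red}$ meeting every component. The curve $T\setminus f^{-1}(P)$ is affine, so over it $f_A$ extends to a map $f'$. The determinant construction applied to $f'$ gives an extension $D'$ of $D_A$ over $Y\setminus P$. The difference $D'-D''$ is a section of $\mathcal O_D(D)$ over $D\setminus P$. Using $\theta$, regard it as a section $\eta$ of $\omega_D$. The residue theorem gives $\sum_{x\in P}\operatorname{Res}_x\eta=0$.

At $x\in P$ take formal coordinates $u,v$ on $\mathcal X_{A'}$ such that, on $Y$, we have $D_{\rm red}=\{v=0\}$ and $\theta=a(u,v)\,du\wedge dv$. Near each $t\in f^{-1}(x)$ choose a local extension of $f_A$. Its image is a graph $v=\varphi_t(u)$ with $\varphi_t\in\mathfrak m_{A'}[[u]]$. The map $f'$ differs from this extension by $\epsilon$ times a meromorphic section of $f^*\Theta$, with $\partial_v$-component $\psi_t\in k((u))$. The principal parts of these sections represent $o$. Hence
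$$\sigma(o)=\pm\sum_{t\in f^{-1}(P)}\operatorname{Res}\big(\psi_t\,a(u,0)\,du\big).$$

If $f^{-1}(x)$ has $n$ points, the equation of $D'$ in the punctured formal neighbourhood of $x$ is
$$\prod_t(v-\varphi_t-\epsilon\psi_t)=\prod_t(v-\varphi_t)-\epsilon v^{n-1}\sum_t\psi_t .$$
The first term on the right defines an extension of $D_A$ regular at $x$. Since $D=\{v^n=0\}$, the polar part of $\eta$ at $x$ is that of $\pm(\sum_t\psi_t)\,\theta/v$. Therefore $\sigma(o)=\pm\sum_x\operatorname{Res}_x\eta=0$. ∎

Let $\Lambda\subset\operatorname{Pic}(Y)$ be the Picard group of the geometric generic fibre of $\mathcal X$, embedded by specialisation. Call a chain *admissible* if it is isolated, its class lies in $\Lambda$, and
$$\Gamma_1+\dots+\Gamma_j\notin\Lambda\qquad(1\le j<n).$$

**Proposition 4.** *An admissible chain whose class $L$ is ample on $Y$ lifts to the normalisation of a rational curve of class $L$ on the geometric generic fibre. Non-isomorphic chains give distinct curves.*

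*Proof.* After extending $R$, the class $L$ extends to $\mathcal X$, and Lemma 3 gives a lift. A node of its geometric generic fibre would specialise to a node of $T$ and split the family into two flat families. This would put a proper initial sum in $\Lambda$. So the geometric generic source is $\mathbb P^1$. It maps birationally onto its image by Lemma 1 and $(*)$. The last assertion follows from uniqueness of stable limits. ∎

## 3. Preparations

The following lemma supplies the distinct gluing points.

**Lemma 5.** *Let $\Gamma\subset Y$ be an integral curve, $S\subset Y$ a finite set, and $b\ge|S|\,(p_a(\Gamma)+1)$ a positive integer. Let $\mathcal A$ be a set of integral curves different from $\Gamma$ such that*
$$A\cdot\Gamma>b\,(A\cdot A')\qquad\text{for all distinct }A,A'\in\mathcal A .$$
*Then at most $b$ members of $\mathcal A$ satisfy $A\cap\Gamma\subset S$.*

*Proof.* We may assume $|\mathcal A|\ge2$, so every member meets $\Gamma$. Let $\gamma$ run over the branches of $\Gamma$ at points of $S$, and let $m_\gamma$ be their multiplicities. Then $\sum m_\gamma\le b$. If $A\cap\Gamma\subset S$, then $A\cdot\Gamma=\sum\operatorname{ord}_\gamma A$. So we can assign to $A$ a branch with $\operatorname{ord}_\gamma A\ge m_\gamma(A\cdot\Gamma)/b$.

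Suppose $A\ne A'$ are assigned the same branch $\gamma$, and put $q=\min(A\cdot\Gamma,A'\cdot\Gamma)/b$. Every element of the local ideal of $A\cap A'$ has order at least $qm_\gamma$ on $\gamma$. If $u$ is a function of order $m_\gamma$ on $\gamma$, the powers $u^i$ with $0\le i<q$ are therefore independent modulo this ideal. So $A\cdot A'\ge q$, contrary to the hypothesis. Thus the assignment is injective. ∎

**From here to the end of Section 5, $X$ is a K3 surface over $\overline{\mathbb Q}$.** Put $\Lambda=\operatorname{Pic}(X)$ and $\rho=\operatorname{rank}\Lambda$. Choose a number field $K$ over which $X$ and $\Lambda$ are defined, and a smooth projective model over an open subset of $\operatorname{Spec}\mathcal O_K$. For a prime $\mathfrak p$ of residue characteristic $p$, let $Y$ be the geometric reduction and $N=\operatorname{Pic}(Y)\supset\Lambda$. "Almost all" means all but finitely many.

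* **(R1)** *For each ample $\alpha\in\Lambda_{\mathbb R}$ there is $c_\alpha>0$ such that, for almost all $\mathfrak p$, the class $\alpha$ is ample on $Y$ and $\alpha\cdot\Gamma\ge c_\alpha$ for every curve $\Gamma\subset Y$.*
* **(R2)** *Fix an ample $h\in\Lambda$ and a bound $n$. For almost all $\mathfrak p$, every effective class on $Y$ of $h$-degree at most $n$ lies in $\Lambda$.*

For (R1), write $\alpha$ as a positive combination of integral ample classes. These remain ample for almost all $\mathfrak p$.

For (R2), integral curves of degree at most $n$ satisfy $-2\le\Gamma^2\le n^2/h^2$, so they have finitely many Hilbert polynomials. The corresponding relative Hilbert scheme of divisors is flat over a dense open subset of the base. Over that subset every such curve lifts to the geometric generic fibre.

Call an ample class $\xi\in\Lambda_{\mathbb R}$ *good* if there are an open cone $U\ni\xi$ and $c>0$ such that $|L|$ contains at least $2^{c\|L\|}$ rational curves for almost all $L\in U\cap\Lambda$. By compactness, Theorem A(1) for $X$ follows once every ample $\xi$ is good.

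**Lemma 6.** *Fix $\mathfrak p$ and $M_0,M_1,\dots,M_r\in\Lambda$, where $r\ge2$ and $M_1,\dots,M_r$ generate $\Lambda$. Suppose that each nonempty word $(j_1,\dots,j_n)$ in $\{1,\dots,r\}$ gives an admissible chain on $Y$ of class $M_0+\sum_iM_{j_i}$, and that different words give non-isomorphic chains. If $\xi$ is ample on $Y$ and interior to the cone spanned by $M_1,\dots,M_r$, then $\xi$ is good.*

*Proof.* Choose $c>0$ such that $\xi/\|\xi\|-2c\sum_{j\ge1}M_j$ is still interior to the cone. Every $L\in\Lambda$ in a small open cone around $\xi$ is then ample on $Y$ and has the form $\sum_{j\ge1}t_jM_j$ with real $t_j\ge2c\|L\|$.

The remainder $L-M_0-\sum\lfloor t_j\rfloor M_j$ lies in a fixed finite subset of $\Lambda$. Express each element of that subset as an integer combination of $M_1,\dots,M_r$. For large $\|L\|$ we obtain
$$L=M_0+\sum_{j\ge1}n_jM_j,\qquad n_j\in\mathbb Z,\quad n_j\ge c\|L\|.$$
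At least $\binom{n_1+n_2}{n_1}\ge2^{c\|L\|}$ words have these multiplicities. Apply Proposition 4 over the completed strict henselisation of $\mathcal O_{K,\mathfrak p}$. The resulting rational curves are defined over $\overline{\mathbb Q}$, since $X$ is not uniruled. ∎

## 4. Picard rank at least two

Assume $\rho\ge2$. By (F1), $X$ contains two distinct rational curves $C,C'$, which we may assume are defined over $K$. For almost all $\mathfrak p$ their reductions are distinct rational curves, again denoted $C,C'$.

In this section $\mathfrak p$ runs over the infinite set of primes given by (F2). Assertions are made for almost all of these primes, and implied constants are independent of $\mathfrak p$.

### 4.1. A shortest new class

Write $x=x_\Lambda+x_\perp$ for the decomposition $N_{\mathbb R}=\Lambda_{\mathbb R}\oplus\Lambda_{\mathbb R}^\perp$. The second summand is nonzero and negative definite. Choose $x_0\in N$ such that $v=(x_0)_\perp$ is nonzero and
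$$d=\sqrt{-v^2}$$
is minimal.

For $\alpha,u,u'\in\Lambda_{\mathbb R}$ with $\alpha^2=1$, and with the same sign in both factors,
$$(d\alpha\pm v+u)\cdot(d\alpha\pm v+u')=d\,(\alpha\cdot u+\alpha\cdot u')+u\cdot u'.\tag{4.1}$$

**Lemma 7.** *We have $d\to\infty$. At the primes where $Y$ is uniruled, $d=O(\sqrt p)$.*

*Proof.* Let $h\in\Lambda$ be ample and $\alpha=h/\sqrt{h^2}$. Fix a bounded fundamental domain for $\Lambda$ inside the positive cone. The coset $x_0+\Lambda$ contains a class $x=d\alpha+v+u$ with $u$ in this domain. By (4.1) and Riemann–Roch, $x$ is effective. It has degree $O(d+1)$ and is not in $\Lambda$. So $d\to\infty$ by (R2).

Suppose $Y$ is uniruled. Put $P=N\cap\Lambda^\perp$ and $\Delta=|\operatorname{disc}\Lambda|$. Since $P$ is primitive, each $y\in P^*$ equals $z_\perp$ for some $z\in N^*$. By (F3), $pz\in N$. Hence $(pz)_\Lambda\in\Lambda^*$, and
$$p\Delta y=\Delta pz-\Delta(pz)_\Lambda\in P.$$
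Thus $|\operatorname{disc}P|\le(p\Delta)^{\operatorname{rank}P}$. By Minkowski's theorem $P$ has a nonzero vector of length $O(\sqrt p)$, and $d$ is at most this length. ∎

### 4.2. A supply of rational curves

Call $\alpha\in\Lambda_{\mathbb R}$ a *direction* if it is ample, $\alpha^2=1$, and $\alpha$ is not a real multiple of an element of $\Lambda$. Since $\rho\ge2$, directions are dense among ample classes of square one. For a direction $\alpha$, the group $\alpha\cdot\Lambda$ is dense in $\mathbb R$.

**Lemma 8.** *Fix a direction $\alpha$ and an integer $s\ge1$. There is a finite set $E\subset\Lambda$, containing $0$ and generating $\Lambda$, with the following property. For almost all $\mathfrak p$, either sign, and every set $S\subset Y$ of at most $s$ points, there are a class $a\in\pm x_0+\Lambda$ and rational curves $A_e\in|a+e|$, for $e\in E$, such that:*

1. *$a=d\alpha\pm v+O(1)$, with error term in $\Lambda_{\mathbb R}$, and $A_e^2=O(d)$;*
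2. *each $A_e$ meets each of $C$ and $C'$ at a point outside $S$.*

*The implied constants do not depend on $S$.*

*Proof.* Put $b=s\,(1+\max(p_a(C),p_a(C')))$ and $\varepsilon=c_\alpha/(10b)$. Let
$$\Lambda_\varepsilon=\{e\in\Lambda:|\alpha\cdot e|<\varepsilon/2\}.$$
This set is infinite and contains an element $e_*$ with $\alpha\cdot e_*>0$. Any element of $\Lambda$ can be moved into $\Lambda_\varepsilon$ by adding a multiple of $e_*$, so $\Lambda_\varepsilon$ generates $\Lambda$. Choose a finite generating set $E\subset\Lambda_\varepsilon$ containing $0$. Then choose $e_0,\dots,e_{2b}\in\Lambda_\varepsilon$ such that the sets $e_i+E$ are pairwise disjoint. These choices do not depend on $\mathfrak p$.

The coset $\pm x_0+\Lambda$ contains a class $a_0=d\alpha\pm v+u_0$ with $u_0=O(1)$. Adding a bounded multiple of $e_*$, we arrange that $2\varepsilon<\alpha\cdot u_0<3\varepsilon$. Each of the classes $x=a_0+e_i+e$ then has the form
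$$x=d\alpha\pm v+u,\qquad u=O(1),\qquad \varepsilon<\alpha\cdot u<4\varepsilon .$$
By (4.1), once $d$ is large, any two of them (equal or not) satisfy
$$0<x\cdot x'\le9\varepsilon d.\tag{4.2}$$
As $\alpha\cdot x>0$, each $x$ is effective.

We claim that every $D\in|x|$ is integral. Since $x_\perp\ne0$, some component $\Gamma$ of $D$ has $\Gamma_\perp\ne0$. By minimality of $d$,
$$\Gamma_\Lambda^2=\Gamma^2-\Gamma_\perp^2\ge d^2-2.$$
The Hodge index theorem gives $\alpha\cdot\Gamma\ge\sqrt{d^2-2}>d-\varepsilon$. Hence $\alpha\cdot(D-\Gamma)<5\varepsilon<c_\alpha$, and $D=\Gamma$ by (R1).

By (F1), each $|x|$ therefore contains a rational curve. Choose one for each $x$. Its intersection numbers with $C$ and $C'$ are at least $c_\alpha d-O(1)>9b\varepsilon d$. By (4.2) and Lemma 5, applied to $C$ and to $C'$, at most $2b$ of the chosen curves fail (2). So one of the $2b+1$ disjoint sets $a_0+e_i+E$ contains no failure. Take $a=a_0+e_i$. ∎

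### 4.3. Every ample class is good

Let $\xi\in\Lambda_{\mathbb R}$ be ample with $\xi^2=1$. Choose directions $\alpha_1,\dots,\alpha_\rho$ forming a basis such that $\xi=\sum t_i\alpha_i$ with all $t_i>0$. Then
$$\sum t_i(\alpha_i+3\xi)=\Big(1+3\sum t_i\Big)\xi ,$$
so the $\alpha_i+3\xi$ also form a basis in which $\xi$ has positive coordinates. Choose a direction $\alpha_0$ so close to $\xi$ that the same holds for the $\alpha_i+3\alpha_0$.

**The curves.** Apply Lemma 8 with $S=C\cap C'$ and sign $+$ to each of $\alpha_1,\dots,\alpha_\rho$. List all the resulting curves, without repetition, as $A_1,\dots,A_r$. Apply it also to $\alpha_0$ with sign $-$, and keep one curve $B$. For each $\Gamma\in\{A_1,\dots,A_r,B\}$ choose
$$y(\Gamma)\in(\Gamma\cap C)\setminus C',\qquad y'(\Gamma)\in(\Gamma\cap C')\setminus C .$$

Let $S'$ consist of these points together with $C\cap C'$. Its size is bounded independently of $\mathfrak p$. Apply Lemma 8 to $\alpha_0$ and $S'$, once with each sign. We get curves $A_*$ (sign $+$) and $B_*$ (sign $-$). For $\Gamma\in\{A_*,B_*\}$ choose
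$$y(\Gamma)\in(\Gamma\cap C)\setminus S',\qquad y'(\Gamma)\in(\Gamma\cap C')\setminus S' .$$

**The classes.** Put $M_0=-C$ and
$$M_j=A_j+A_*+B+B_*+2C+2C'\qquad(1\le j\le r).$$
The copies of $x_0$ cancel, so $M_j\in\Lambda$. The differences of these classes include a generating set $E$ from Lemma 8, so $M_1,\dots,M_r$ generate $\Lambda$. If $A_j$ came from $\alpha_i$, then
$$M_j=d(\alpha_i+3\alpha_0)+O(1).$$
Since $d\to\infty$, the class $\xi$ is interior to the cone spanned by $M_1,\dots,M_r$.

**The chains.** Given a word $(j_1,\dots,j_n)$, concatenate the blocks
$$(A_{j_1},C',A_*,C),\ \dots,\ (A_{j_n},C',A_*,C),$$
followed by $n$ copies of $(B,C',B_*,C)$, and delete the final $C$. Glue each curve $\Gamma\ne C,C'$ to a neighbouring $C$ at $y(\Gamma)$, and to a neighbouring $C'$ at $y'(\Gamma)$.

On each such $\Gamma$ we have $y(\Gamma)\ne y'(\Gamma)$, since neither point lies in $C\cap C'$. On each copy of $C$ or $C'$, one gluing point lies in $S'$ and the other does not. So this is a chain, of class $M_0+\sum_iM_{j_i}$.

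Along the chain, the coefficient of $v$ in the initial sums starts at $1$ and rises to $2n$. It then falls, reaching $0$ only at the last component. So no proper initial sum lies in $\Lambda$. The two ends have opposite signs, so no isomorphism between two such chains reverses the order. Hence different words give non-isomorphic chains.

Every node joins $C$ or $C'$ to a curve from Lemma 8. By (2.1) and Lemma 8(1), $\delta(f)=O(d)$, *uniformly in the word*. If $Y$ is uniruled, Lemma 7 gives $\delta(f)=O(\sqrt p)$, so $3\delta(f)<p$ for almost all such primes. Thus, for almost all $\mathfrak p$, Lemma 2 shows that all these chains are isolated, and hence admissible.

Fix one such prime at which $\xi$ is ample on $Y$. Lemma 6 shows that $\xi$ is good. ∎

## 5. Picard rank one

Let $\Lambda=\mathbb ZH$. There are now no irrational directions, so we use isometries of $N$ instead. To obtain them we prescribe $N$ at one prime $\ell$, adapting an argument of Charles [Cha, §4].

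**Lemma 9.** *After enlarging $K$, there are infinitely many $\mathfrak p$ such that $Y$ is not uniruled, $N$ has no class of square $-2$, and $N$ contains a class $v\perp H$ for which $-v^2H^2$ is not a square.*

*Proof.* Let $V=H^\perp\subset H^2(X_{\mathbb C},\mathbb Z)$, a lattice of rank 21. We use the following theorems of Zarhin and Tankeev, for which see [Cha, §§2–4].

* The Hodge endomorphisms of $V_{\mathbb Q}$ form a totally real or CM field $E$. As 21 is odd, $E$ is totally real. The dimension $\dim_EV_{\mathbb Q}$ is then odd and at least 3.
* The intersection form is $\operatorname{Tr}_{E/\mathbb Q}\phi$ for a nondegenerate symmetric $E$-bilinear form $\phi$.
* For each $\ell$, after enlarging $K$, the Galois image $G$ on $V\otimes\mathbb Z_\ell\subset H^2_{\text{ét}}(X,\mathbb Z_\ell(1))$ is a Zariski dense subgroup of $(\operatorname{Res}_{E/\mathbb Q}SO(\phi))(\mathbb Q_\ell)$.

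The last group is semisimple, so the compact Zariski dense subgroup $G$ is open in it.

Choose a large odd prime $\ell$, unramified in $E$, such that $-2H^2$ is a non-residue modulo $\ell$. Then $V\otimes\mathbb Z_\ell=\bigoplus_{\lambda\mid\ell}V_\lambda$, where each $V_\lambda$ is a unimodular quadratic $\mathcal O_{E,\lambda}$-module of odd rank $\ge3$. Enlarge $K$ so that $G$ acts trivially modulo $\ell$. Then $1$ is the only root of unity that can occur as an eigenvalue of an element of $G$.

Let $G^\circ\subset G$ consist of those $g$ such that, on each $V_\lambda$, the eigenvalue $1$ is simple and a primitive fixed vector $v_\lambda$ has $\phi(v_\lambda,v_\lambda)$ of valuation one. This set is invariant under conjugation. It is open, because every element of an odd special orthogonal group has eigenvalue $1$, and a simple eigenline varies continuously.

It is also nonempty. Each $V_\lambda$ contains a hyperbolic plane, and hence a primitive $v_\lambda$ with $\phi(v_\lambda,v_\lambda)=\ell$. Let $g$ fix $v_\lambda$ and act on the even-dimensional space $v_\lambda^\perp$ by a rotation close to the identity without eigenvalue $1$. Then $g\in G^\circ$.

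By Chebotarev's theorem, infinitely many $\mathfrak p$ have Frobenius in $G^\circ$. The Tate conjecture holds for K3 surfaces over finite fields of odd characteristic [MP], and $N\otimes\mathbb Z_\ell$ is saturated in $H^2_{\text{ét}}(Y,\mathbb Z_\ell(1))$. So for almost all of these primes
$$N\otimes\mathbb Z_\ell=\mathbb Z_\ell H\oplus\bigoplus_\lambda\mathcal O_{E,\lambda}v_\lambda ,$$
and the form on the last sum is $\ell$ times a unimodular form.

Every $x\in N$ thus satisfies $x^2\equiv a^2H^2\pmod\ell$ for some $a$, so $x^2\ne-2$. Some $v\in N\cap H^\perp$ has $v^2$ of $\ell$-adic valuation one, so $-v^2H^2$ is not a square. Finally, $\operatorname{rank}N=1+[E:\mathbb Q]\le8$, so $Y$ is not uniruled by (F3). ∎

By (R1) and (R2), we can fix such a prime for which $H$ is ample on $Y$ and is not a sum of two nonzero effective classes there. Since $Y$ has no $(-2)$-curves, its nonzero effective classes are exactly the $x\in N$ with $x^2\ge0$ and $x\cdot H>0$.

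**The curves.** By Pell's equation, $\mathbb ZH\oplus\mathbb Zv$ has a hyperbolic rotation of infinite order preserving the positive cone. Extend it by the identity on the orthogonal complement. Some power $\gamma$ preserves $N$, and hence preserves the effective classes. Replacing $\gamma$ by its inverse if necessary,
$$H_n:=\gamma^nH=\cosh(n\tau)\,H+\kappa\sinh(n\tau)\,v$$
for some $\tau,\kappa>0$. Therefore
$$H_m\cdot H_n=H^2\cosh((m-n)\tau),\qquad H_n+H_{-n}=t_nH,$$
where the trace $t_n=2\cosh(n\tau)$ is a positive integer. No $H_n$ is a sum of two nonzero effective classes. So (F1) gives a rational curve $C_n\in|H_n|$ for each $n\in\mathbb Z$.

*Claim.* Given finite sets $I\subset\mathbb Z$ and $S\subset Y$, there are arbitrarily large $n$ such that both $C_n$ and $C_{-n}$ meet every $C_i$, $i\in I$, outside $S$.

To see this, put $b=(|S|+1)(p_a(H)+1)$ and let $n$ range over $q,\dots,q+2b|I|$. For a fixed sign, the mutual intersection numbers of the $C_{\pm n}$ are bounded independently of $q$. Their intersection numbers with each $C_i$ tend to infinity with $q$. So for large $q$, Lemma 5 excludes at most $b$ values of $n$ for each sign and each $i$. At least one value remains, proving the claim.

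Apply the claim three times to choose $0<n_1<n_2<n_3$. At step $k$, take $I=\{0,\pm n_1,\dots,\pm n_{k-1}\}$, and let $S$ be the set of points lying on at least two of the curves $C_i$, $i\in I$.

Put $J=\{0,\pm n_1,\pm n_2,\pm n_3\}$. For $i,j\in J$ with $|i|<|j|$ we obtain a point $x_{ij}=x_{ji}\in C_i\cap C_j$ lying on no $C_k$ with $k\in J\setminus\{i\}$ and $|k|<|j|$. It follows that $x_{ij}\ne x_{jk}$ whenever $|i|,|j|,|k|$ are pairwise distinct. So a sequence in $J$ defines a chain if any three consecutive terms have distinct absolute values.

**The chains.** Consider the blocks
$$W_1=(n_1,n_2,n_3),\qquad W_2=(n_1,0,n_2,n_3),\qquad W_-=(-n_1,-n_2,-n_3).$$
To a word $(j_1,\dots,j_n)$ in $\{1,2\}$ attach the chain $W_{j_1}\cdots W_{j_n}W_-^{\,n}$. With $t=t_{n_1}+t_{n_2}+t_{n_3}$, its class is $\sum_iM_{j_i}$, where
$$M_1=tH,\qquad M_2=(t+1)H .$$

Every proper initial sum has positive $v$-coefficient, and the chain is isolated by Lemma 2. So it is admissible. As in §4.3, different words give non-isomorphic chains. Since $M_1$ and $M_2$ generate $\Lambda$, Lemma 6 with $M_0=0$ shows that $H$ is good. ∎

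## 6. Proofs of the theorems

**Proof of Theorem A(1).** Sections 4 and 5 prove it over $\overline{\mathbb Q}$. In general, $X$ and its line bundles come by base change from the generic fibre of a smooth projective family over a smooth $\overline{\mathbb Q}$-variety $B$. The cone $\Sigma$ lies in a cone spanned by finitely many integral ample classes. Shrink $B$ so that these are relatively ample, and pick $b\in B(\overline{\mathbb Q})$. The theorem then holds for the fibre $X_b$ and the cone $\Sigma\subset\operatorname{Pic}(X_b)_{\mathbb R}$.

Choose an injective local homomorphism $\mathcal O_{B,b}\to\overline{\mathbb Q}[[t]]$. A rational curve on $X_b$ of class $L\in\Sigma\cap\operatorname{Pic}(X)$ is an admissible chain of length one, by Lemma 2. By Proposition 4, distinct such curves lift to distinct rational curves of class $L$ on the geometric generic fibre. On a non-uniruled K3 surface, the set of rational curves is unchanged by extension of algebraically closed fields. This gives the assertion for $X$. ∎

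**Proof of Theorem A(2).** By the Lefschetz principle we may work over $\mathbb C$. By (1), it suffices to prove the following standard step: if $\Gamma\in|L|$ is integral of geometric genus $g<p_a(L)$, then $|L|$ contains an integral curve of geometric genus $g+1$.

Put $\delta=p_a(L)-g$. Let $\mathcal B$ be the product of the semiuniversal deformation spaces of the singularities of $\Gamma$; it is smooth. A reduced plane curve singularity deforms to as many nodes as its delta invariant, and these nodes can be smoothed independently [DH]. Hence the closed analytic subset of $\mathcal B$ where the total delta invariant is at least $\delta-1$ has codimension at most $\delta-1$ at the origin.

A neighbourhood of $[\Gamma]$ in $|L|$ consists of integral curves and maps to $\mathcal B$. Since $\dim|L|=p_a(L)$, the preimage of this subset has dimension at least $p_a(L)-(\delta-1)=g+1$. Its members have geometric genus at most $g+1$. Integral curves of geometric genus at most $g$ on a complex K3 surface move in dimension at most $g$ (see [CGL, Proposition 2.9]). So some member has genus exactly $g+1$. ∎

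Corollary B is the case $\Sigma=\mathbb R_{\ge0}H$.

**Proof of Theorem C.** Spread out $X$, its line bundles, and two rational curves $C,C'$ over a smooth $\overline{\mathbb F}_p$-variety $B$. The Tate conjecture [MP] implies that K3 surfaces over $\overline{\mathbb F}_p$ have even Picard rank, and that those of infinite height have rank 22 [Hu, Chapters 17–18]. So every closed fibre has larger Picard rank than $X$, and $X$ has finite height. Finite height is an open condition and forces Picard rank at most 20. By (F3), after shrinking $B$, no fibre is uniruled.

Since $B$ has only countably many open subsets, there is a sequence of closed points that eventually lies in each nonempty one. Use this sequence in place of the primes of (F2). At each point $b$, take $R=\overline{\mathbb F}_p[[t]]$ with an injective local homomorphism $\mathcal O_{B,b}\to R$. Properties (R1) and (R2) hold with the same proofs. Lemma 6 and Section 4 then apply unchanged, and the uniruled case does not occur. ∎

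## References

[Ar] M. Artin, *Supersingular K3 surfaces*, Ann. Sci. École Norm. Sup. 7 (1974).

[Ba] J. Baltes, *Singular rational curves on elliptic K3 surfaces*, arXiv:2111.07808.

[BHT] F. Bogomolov, B. Hassett, Y. Tschinkel, *Constructing rational curves on K3 surfaces*, Duke Math. J. 157 (2011).

[Cha] F. Charles, *On the Picard number of K3 surfaces over number fields*, Algebra Number Theory 8 (2014).

[Che] X. Chen, *Rational curves on K3 surfaces*, J. Algebraic Geom. 8 (1999).

[CG] X. Chen, F. Gounelas, *Curves of maximal moduli on K3 surfaces*, Forum Math. Sigma 10 (2022).

[CGL] X. Chen, F. Gounelas, C. Liedtke, *Curves on K3 surfaces*, Duke Math. J. 171 (2022).

[CGL2] X. Chen, F. Gounelas, C. Liedtke, *Rational curves on lattice-polarised K3 surfaces*, Algebr. Geom. 9 (2022).

[DH] S. Diaz, J. Harris, *Ideals associated to deformations of singular plane curves*, Trans. Amer. Math. Soc. 309 (1988).

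[Hu] D. Huybrechts, *Lectures on K3 surfaces*, Cambridge University Press, 2016.

[IIL] K. Ito, T. Ito, C. Liedtke, *Deformations of rational curves in positive characteristic*, J. Reine Angew. Math. 769 (2020).

[Ko] J. Kollár, *Rational curves on algebraic varieties*, Springer, 1996.

[LL] J. Li, C. Liedtke, *Rational curves on K3 surfaces*, Invent. Math. 188 (2012).

[MP] K. Madapusi Pera, *The Tate conjecture for K3 surfaces in odd characteristic*, Invent. Math. 201 (2015).

[Sh] T. Shioda, *An example of unirational surfaces in characteristic p*, Math. Ann. 211 (1974).

[SSTT] A. N. Shankar, A. Shankar, Y. Tang, S. Tayou, *Exceptional jumps of Picard ranks of reductions of K3 surfaces over number fields*, Forum Math. Pi 10 (2022).

[Ta] S. Tayou, *Picard rank jumps for K3 surfaces with bad reduction*, Algebra Number Theory 19 (2025).
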